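# Kernels and thin images of quantum representations in low genus

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the kernel of the SO(3) quantum representation of the mapping class group in genus 3 and 4 at the prime 5, and in genus 2 at the prime 7. It is generated by the $p$-th powers of Dehn twists, together with the hyperelliptic involution in genus 2. In these cases the image is thin: it is Zariski dense, but has infinite index in the unitary group of the integral TQFT lattice. We also treat twenty cases with marked points. As an application, we prove the conjecture that braiding Fibonacci anyons yields no leakage-free entangling two-qubit gate. The main tool is a global Torelli theorem for a class of complex variations of Hodge structure over compact bases of any dimension.

## 1. Introduction

Let $p\ge5$ be prime. Let $\mathrm{Mod}_{g,n}$ be the pure mapping class group of a surface of genus $g$ with $n$ marked points, and put
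$$k=2g-2+n,\qquad m=3g-3+n .$$
Give every marked point the colour 2. The SO(3) TQFT [BHMV] provides a representation
$$\rho_p:\mathrm{Mod}_{g,n}\to \mathrm{PGL}(V).$$
For $p=5$ this is the Fibonacci representation.

The kernel of $\rho_p$ contains the subgroup $N_p$ generated by the $p$-th powers of all Dehn twists. The image $\Gamma$ preserves a Hermitian lattice over $\mathbb Z[\zeta_p]$ [GMW, GM]. So $\Gamma$ lies in an arithmetic group $\Lambda$, the projective unitary group of that lattice. There are two basic questions.

1. Is $\ker\rho_p=N_p$?
2. Does $\Gamma$ have finite index in $\Lambda$?

The second makes precise the hope of Gilmer, Masbaum and van Wamelen [GMW] that the image is the automorphism group of "some (yet to be found) structure", as $\mathrm{Sp}_{2g}(\mathbb Z)$ is for the action on homology.

### Previous results

* The image is Zariski dense for $p=5$ (the torus aside), by Freedman–Larsen–Wang [FLW]. It is Zariski dense for closed surfaces of genus at least 2, by Larsen–Wang [LW]. Detcherry–Godfard–Santharoubane [DGS] proved density for all colourings in genus at least 3, and determined the congruence closure away from $p$. Such results do not distinguish thin groups from arithmetic ones.
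* Detcherry–Santharoubane [DS] gave upper bounds for the kernel in terms of $N_p$ and the Johnson subgroup. Funar–Pitsch [FP] proved a dichotomy relating the two questions. See also the survey [Fu].
* Exact answers were known in real rank one. Funar–Kohno [FK] treated three-strand braids. Deroin–Marché [DM] proved that for $p=5$ and $(g,n)=(0,4),(0,5),(1,2),(1,3),(2,1)$, the representation is the holonomy of a compact complex hyperbolic orbifold. In those cases the image is a lattice.

I know of no closed surface of genus at least 2, and no prime $p\geq5$, for which either question had been answered.

### New results

Consider the range
$$p=5,\ \ 4\le k\le 7,\qquad\text{or}\qquad p=7,\ \ 2\le k\le3. \tag{$*$}$$
It includes the closed surfaces with $(p,g)=(5,3),(5,4),(7,2)$.

**Theorem A.** *In the range $(*)$ we have $\ker\rho_p=N_p$, except that for $(g,n)=(2,0)$ the kernel is generated by $N_p$ and the hyperelliptic involution.*

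**Theorem B.** *In the range $(*)$, the group $\Gamma$ has infinite index in $\Lambda$. It acts properly and cocompactly on a contractible complex manifold of dimension $m$. For a suitable choice of the root of unity, this manifold embeds equivariantly in $\mathbb P(V)$. If $n=0$, then $\Gamma$ has finite index in the group of all projective unitary transformations preserving this submanifold.*

In particular the image is thin for $g=3$, $p=5$, the case whose lattice is constructed explicitly in [GMW]. The structure that determines it, up to finite index, is a submanifold of projective space and not a lattice with tensors. It also follows that $\mathrm{Mod}_3/N_5$ and $\mathrm{Mod}_4/N_5$ are linear. They are virtually fundamental groups of closed aspherical manifolds of dimensions 12 and 18.

The next theorem settles the question studied by Cui, Tian, Vasquez, Wang and Wong [CTVWW], who conjectured this answer.

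**Theorem C.** *Encode two qubits in six Fibonacci anyons. Every braid that preserves the computational subspace $\mathbb C^2\otimes\mathbb C^2$ acts on it as $U_1\otimes U_2$ or $\mathrm{SWAP}\circ(U_1\otimes U_2)$. This holds for either total charge, and also for the encoding in eight anyons.*

The proofs use Godfard's Hodge structures on quantum representations [Go]. Section 2 proves a general global Torelli theorem. Sections 3 and 4 verify its infinitesimal hypothesis for $p=5,7$, with no upper bound on the genus.

The upper bounds in $(*)$ arise because the Torelli theorem allows at most four Hodge bundles. I do not settle larger surfaces, larger primes, or the closed genus 2 surface at $p=5$.

## 2. A global Torelli theorem

Let $Y$ be a compact connected effective complex orbifold of dimension $m\geq1$, with universal cover $\widetilde Y$ and fundamental group $\pi$. Let $h$ be a nondegenerate Hermitian form on a vector space $V$, and let $\rho:\pi\to \mathrm{PU}(V,h)$ be a homomorphism.

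A *variation of Hodge structure* is a smooth, $\rho$-equivariant, $h$-orthogonal splitting
$$\widetilde Y\times V=E^0\oplus\dots\oplus E^w$$
with two properties:

* $(-1)^jh$ is positive definite on $E^j$;
* the subbundles $F^j=E^0\oplus\dots\oplus E^j$ are holomorphic, and $dF^j\subset F^{j+1}\otimes\Omega^1$.

Write $\langle\,,\rangle$ and $|\cdot|$ for the Hodge metric, which is $(-1)^jh$ on $E^j$.

We use the following standard facts [Gr]. The flat connection decomposes as $d=\nabla+\theta+\theta^*$. Here $\nabla$ is the Chern connection of the bundles $E^j\cong F^j/F^{j-1}$, and $\theta:E^j\to E^{j+1}\otimes\Omega^1$ is holomorphic. The operators $\theta_\xi$, for $\xi\in T_x\widetilde Y$, commute with each other. If $v$ is a local holomorphic section of $E^j$ with $|v(x)|=1$ and $\nabla v(x)=0$, then at $x$
$$-\partial_\xi\bar\partial_\xi\log|v|^2=|\theta_\xi v|^2-|\theta_\xi^*v|^2. \tag{1}$$

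Let $\mathbb P_+\subset\mathbb P(V)$ be the set of $h$-positive lines.

**Theorem D.** *Suppose that $w\le3$, that $E^0$ has rank one, and that $\theta:T\widetilde Y\to\mathrm{Hom}(E^0,E^1)$ is an isomorphism. Then:*

1. *$\widetilde Y$ is a manifold, and $\ell:x\mapsto E^0_x$ is a proper holomorphic embedding $\widetilde Y\to\mathbb P_+$.*
2. *$\rho$ is faithful and has discrete image.*
3. *The fixed set of every finite subgroup of $\pi$ is nonempty and contractible. In particular $\widetilde Y$ is contractible.*

Over curves, Hodge theory has been used to prove thinness by Filip [Fi]; see also [Ly]. Step 2 of the proof below adapts the familiar fact that complete spacelike submanifolds of maximal dimension in pseudo-hyperbolic space are graphs (see [CTT]). The additional ingredients are a sharp Schwarz lemma and a thickening of $\widetilde Y$.

The derivative of $\ell$ is $\theta|_{E^0}$, so $\ell$ is an immersion. It is invariant under the local groups of $\widetilde Y$, so these groups are trivial. Give $\widetilde Y$ the metric $|\xi|=\|\theta_\xi|_{E^0}\|$. It is complete because $Y$ is compact.

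**Lemma 1.** *For every tangent vector $\xi$, the map $\theta_\xi:E^2\to E^3$ has operator norm at most $|\xi|$.*

*Proof.* Let $a$ be the maximum of this norm over all unit tangent vectors. It exists by compactness, and we may assume $a>0$. Suppose it is attained at $\xi\in T_x\widetilde Y$, and put $D=\theta_\xi$. Choose unit vectors $v_j\in E^j_x$ with
$$Dv_0=v_1,\qquad Dv_2=av_3,\qquad D^*v_3=av_2 .$$
Then $D^*v_1=v_0$. Put $b=|Dv_1|$ and $c=|D^*v_2|$.

We first show $c\le b$. Write $D^*v_2=c\,\theta_\eta v_0$ with $|\eta|=1$. Since $D$ and $\theta_\eta$ commute,
$$ac=\langle D^2\theta_\eta v_0,v_3\rangle=\langle\theta_\eta Dv_1,v_3\rangle\le ab .$$

Let $\lambda=\langle\cdot,v_3\rangle\in(E^3_x)^*$. Extend $v_0,v_1,v_2,\lambda$ to local holomorphic sections whose covariant derivatives vanish at $x$. Extend $\xi$ holomorphically by the equation $\theta_\xi v_0=v_1$. The function
$$\log\frac{|\lambda(\theta_\xi v_2)|^2\,|v_0|^2}{|v_1|^2\,|v_2|^2\,|\lambda|^2}$$
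has a maximum at $x$. The function $\lambda(\theta_\xi v_2)$ is holomorphic and nonzero near $x$. Applying $\partial_\xi\bar\partial_\xi$ and using (1) gives
$$0\ \ge\ -1+(b^2-1)+(a^2-c^2)+a^2\ \ge\ 2a^2-2 .$$
The four terms come from $v_0,v_1,v_2,\lambda$, in that order. Hence $a\le1$. ∎

*Proof of Theorem D.*

**Step 1: thickening.** The negative index of $h$ is $s=m+\operatorname{rk}E^3$. Define
$$M=\{(x,v): v=v_0+v_3\in E^0_x\oplus E^3_x,\ \ |v_0|^2-|v_3|^2=1\},\qquad \Phi(x,v)=v\in V .$$
This is a connected manifold of real dimension $2s+1$. The circle acts freely on it by scalar multiplication.

Using $\nabla$, write a tangent vector to $M$ as $(\xi,u)$, where $u\in E_x^0\oplus E_x^3$ and $\operatorname{Re}h(u,v)=0$. Then
$$d\Phi(\xi,u)=u+\theta_\xi v_0+\theta_\xi^*v_3 .$$
The three terms lie in the mutually orthogonal spaces $E^0\oplus E^3$, $E^1$ and $E^2$.

Let $\mathcal H\subset TM$ be the distribution defined by $h(u,v)=0$. It has real rank $2s$. On $\mathcal H$ put
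$$G(\xi,u)=|\xi|^2-h(u,u).$$
This is positive definite, because $h$ has only one positive direction on $E^0\oplus E^3$. By Lemma 1, on $\mathcal H$ we have
$$-h(d\Phi,d\Phi)=|\xi|^2|v_0|^2-|\theta^*_\xi v_3|^2-h(u,u)\ \ge\ G. \tag{2}$$

A path tangent to $\mathcal H$ of finite $G$-length stays in a compact subset of $M$. To see this, note first that its projection to $\widetilde Y$ has finite length. Next, $h(u,v)=0$ gives $|u_0|\,|v_0|\le|u_3|\,|v_3|$. Hence
$$-h(u,u)\ge \frac{|u_3|^2}{1+|v_3|^2},$$
so $\operatorname{arsinh}|v_3|$ stays bounded along the path.

**Step 2: projection.** Choose any $h$-orthogonal splitting $V=P\oplus Q$ with $P$ positive definite and $Q$ negative definite. Give $Q$ the Euclidean metric $-h$, and put $q=\mathrm{pr}_Q\circ\Phi:M\to Q$.

By (2), $\|dq\|^2\ge G$ on $\mathcal H$. Since the dimensions agree, $dq:\mathcal H\to Q$ is an isomorphism at every point. So a smooth path in $Q$ lifts uniquely, from any point over its starting point, to a path tangent to $\mathcal H$. The $G$-length of the lift is at most the length of the path. By Step 1, the lift exists along the whole path.

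Put $C=q^{-1}(0)$. Lifting the segments issuing from $0$ gives a diffeomorphism $C\times Q\to M$, whose inverse is obtained by lifting the reversed segments. Thus $C$ is a connected one-manifold. The circle acts freely on $C$, so $C$ is a single orbit. We have proved:

> For every maximal positive subspace $P\subset V$, the set $\Phi^{-1}(P)$ is one circle orbit.

Let $x_P\in\widetilde Y$ be the point below this orbit.

**Step 3: conclusions.** If $\ell(x)=\ell(y)$, choose $P$ containing this line. Then $x=x_P=y$, so $\ell$ is injective.

Now fix $P$, and let $v\in E^0_x$ be a unit vector. Lifting the segment from $\mathrm{pr}_Qv$ to $0$ gives
$$\operatorname{dist}(x,x_P)\le\|\mathrm{pr}_Qv\|.$$
So $\ell$ is proper, which proves assertion 1. Assertion 2 follows, because $\pi$ acts faithfully and properly on $\widetilde Y$ and $\ell$ is equivariant.

Let $F\subset\pi$ be finite. The preimage of $\rho(F)$ in $\mathrm U(V,h)$ is compact, so it preserves some splitting $P\oplus Q$. For $x\in\widetilde Y$ and $t\in[0,1]$, choose a unit vector $v\in E^0_x$. Starting at $(x,v)$, lift the segment from $\mathrm{pr}_Qv$ to $t\,\mathrm{pr}_Qv$, and let $c_t(x)\in\widetilde Y$ be the projection of the endpoint.

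The distribution $\mathcal H$ is invariant under the circle and under the lifts of $F$. So $c_t(x)$ does not depend on $v$, and $c_t$ commutes with $F$. We have $c_1=\mathrm{id}$ and $c_0\equiv x_P$. Hence $x_P$ is fixed by $F$, and $c_t$ contracts $\widetilde Y^F$ to it. ∎

## 3. The Hodge structures of the quantum representations

From now on $p\in\{5,7\}$.

### 3.1 Background

Let $X=\overline{\mathcal M}^{\,p}_{g,n}$ be the compact orbifold obtained from $\overline{\mathcal M}_{g,n}$ by adjoining, at each node $e$, a $p$-th root $t_e$ of the smoothing parameter. Its fundamental group is $\mathrm{Mod}_{g,n}/N_p$. The space underlying its universal cover is the quotient of augmented Teichmüller space by $N_p$. See [DM, §2].

The colours are $0,2,\dots,p-3$. A triple of colours is *admissible* if it satisfies the triangle inequalities and has sum at most $2p-4$. Up to order, the admissible triples are
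$$p=5:\ 000,\ 022,\ 222;\qquad p=7:\ 000,\ 022,\ 044,\ 222,\ 224,\ 244 .$$
The space $V_g(\lambda_1,\dots,\lambda_n)$ has a basis indexed by the admissible colourings of any trivalent graph of genus $g$ with legs coloured $\lambda_i$. By "edge" we always mean an internal edge. The Dehn twist dual to an edge of colour $c$ acts by $\mu_c=A^{c(c+2)}$, where $A$ is a primitive $2p$-th root of unity [BHMV].

These spaces form flat vector bundles on finite gerbes over the orbifolds $\overline{\mathcal M}^{\,p}_{g,n}$. Their projectivizations descend to the orbifolds. We use the following result.

**Theorem (Godfard [Go]).** *The flat bundles of a complex modular functor carry polarizable complex variations of Hodge structure such that all gluing, vacuum and permutation isomorphisms are isomorphisms of variations.*

We index the Hodge bundles so that $\theta$ raises the index by one. The indices are a priori rational. The *first piece* of a variation is its nonzero Hodge bundle of lowest index.

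On a boundary stratum, the variation splits into *blocks* indexed by the colourings of the nodes. Up to a shift of index, each block is the tensor product of the variations attached to the components. In particular, at a point with trivalent dual graph, the basis vector of a colouring has index
$$\sum_{\text{vertices }v}\delta(\text{colours at }v)+\text{constant}. \tag{3}$$
Here $\delta$ is a symmetric function on admissible triples; any shift attached to an edge is shared between its two ends. We normalize $\delta(222)=0$ and drop the constant.

Godfard also computes Hodge numbers. We need degrees as well, so we derive both directly.

Degrees on orbifold curves and their gerbes are rational numbers, computed on finite covers. Flat bundles have degree zero. By (1), the first piece has positive degree if $\theta$ is nonzero on it. Likewise the last piece has negative degree if $\theta$ maps nontrivially into it.

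### 3.2 The choice of root of unity

The Dehn twist at a node multiplies $t_e$ by $\zeta=e^{\pm2\pi i/p}$, the sign depending only on orientation conventions. Since $\mu_0=1$, $\mu_2=A^8$ and $\mu_4=\mu_2^3$, we can choose $A$ so that
$$p=5:\ \ \mu_0/\mu_2=\zeta;\qquad p=7:\ \ \mu_4/\mu_2=\zeta,\quad\mu_0/\mu_2=\zeta^3 .$$
Different choices of $A$ give Galois conjugate representations. So this choice affects neither the kernel nor the index $[\Lambda:\Gamma]$.

### 3.3 Four-holed spheres and one-holed tori

The curve $B=\overline{\mathcal M}^{\,p}_{0,4}$ is a sphere with three cone points of order $p$, so $\deg K_B=1-3/p$. By the lantern relation, the product of the three twists on $V_0(a,b,c,d)$ is the scalar $\mu_a\mu_b\mu_c\mu_d$. Dividing one twist by this scalar gives a flat bundle on $B$ itself, without changing any degrees.

Let $L\to L'\otimes K_B$ be a nonzero map of line bundles. Suppose that at the $i$-th cone point, the eigenvalue of the twist on $L'$ is $\zeta^{\kappa_i}$ times its eigenvalue on $L$, with $1\le\kappa_i<p$. By equivariance, the map vanishes there to an order congruent to $\kappa_i-1$ modulo $p$. Therefore
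$$\deg L-\deg L'=1-\frac{\kappa_1+\kappa_2+\kappa_3}{p}-z\qquad\text{for some integer }z\ge0. \tag{4}$$

**Lemma 2.** *For $p=5$ we have $\delta(000)=\delta(022)=\frac12$. For $p=7$ we have $\delta(224)=\frac12$, and $\delta=1$ on $000,022,044,244$.*

*The first pieces of the following variations are line bundles of the stated degrees.*

| $p$ | variations | degrees |
|---|---|---|
| 5 | $V_0(2,2,2,2),\ V_0(0,2,2,2),\ V_0(0,0,2,2)$ | $1/5,\ 0,\ 0$ |
| 7 | $V_0(2,2,2,2),\ V_0(4,2,2,2),\ V_0(4,4,2,2)$ | $3/7,\ 2/7,\ 1/7$ |
| 7 | $V_1(2),\ V_1(4)$ | $1/168,\ 0$ |

*For the first variation in each row, the second piece is also a line bundle, and the map $\theta$ from the first piece to the second vanishes nowhere.*

*Proof.* The entries of degree zero have rank one, so their first piece is flat.

*Rank two in genus zero.* Consider $V_0(2,2,2,2)$ for $p=5$, and $V_0(4,2,2,2)$ and $V_0(4,4,2,2)$ for $p=7$. At each cone point the node takes the colour 2 and one other colour $c$. Write $\mu_c/\mu_2=\zeta^{\kappa_i}$. The triples $(\kappa_i)$ are respectively
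$$(1,1,1),\qquad(1,1,1),\qquad(1,1,3).$$

These representations are not unitary. Indeed, rescale the three twists by $p$-th roots of unity so that they have determinant one. Their product is then $1$, and their eigenvalues are $-e^{\pm\pi i\kappa_j/p}$ for $j=1,2,3$. If they lay in $\mathrm{SU}(2)=S^3$, their negatives would lie at distances $\pi\kappa_j/p$ from $1$ and have product $-1$. This contradicts the triangle inequality, since $\sum\kappa_j<p$.

Hence $\theta\ne0$. There are two Hodge line bundles $L,L'$ with consecutive indices, and $\deg L=-\deg L'>0$. Put $\kappa_i'=\kappa_i$ if $L$ is the line of colour 2 at the $i$-th cone point, and $\kappa'_i=p-\kappa_i$ otherwise. By (4),
$$0<2\deg L=1-\frac1p\sum\kappa'_i-z .$$
Thus $z=0$ and $\sum\kappa'_i<p$. Moreover $\sum\kappa_i'$ is odd, because $\deg L\in\frac1p\mathbb Z$. These conditions force $\kappa'_i=\kappa_i$ for all $i$.

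So $L$ has colour 2 at every cone point, and its degree is respectively $1/5$, $2/7$, $1/7$. When the triple is $(1,1,1)$, the map $\theta$ has no zeros.

*The function $\delta$.* Computing the index of the line $V_0(a,a,0,0)$ at two different cone points gives $\delta(0aa)=\delta(000)$. The rank two cases give the following equations.

* For $p=5$: $\ 2\delta(022)=1$.
* For $p=7$: $\ \delta(244)=1$, $\ 2\delta(244)=2\delta(224)+1$, and $2\delta(000)=\delta(244)+1$.

These determine $\delta$.

*The variation $V_0(2,2,2,2)$ for $p=7$.* By (3), it has three Hodge line bundles $L_0,L_1,L_2$, of colours $2,4,0$ at every cone point.

Both maps $\theta$ are nonzero. Otherwise $L_0$ or $L_2$ would be flat, and the lantern relation would give $\mu_2^3=\mu_2^4$ or $1=\mu_2^4$. Put $d_j=\deg L_j$. By (4),
$$d_0-d_1=\tfrac47-z_1,\qquad d_1-d_2=\tfrac17-z_2,\qquad d_0+d_1+d_2=0 .$$
Then $0<-3d_2=\frac67-z_1-2z_2$. So $z_1=z_2=0$, $d_0=3/7$, and the first map $\theta$ has no zeros.

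*The variation $V_1(2)$ for $p=7$.* The loop has colour 2 or 4, giving line bundles $L_0,L_1$ of indices 0 and 1.

Suppose $\theta=0$. Then the two standard twists $\alpha,\beta$ have commuting images, which are equal by the braid relation. Since $(\alpha\beta)^6$ acts as a scalar, we get $\zeta^{12}=1$, which is false. Hence $\theta\neq0$.

The canonical bundle of $\overline{\mathcal M}^{\,p}_{1,1}$ has degree $\frac1{12}-\frac1{2p}$. Therefore
$$0<2\deg L_0=\tfrac1{84}-\deg(\text{zeros of }\theta).$$
Every point of $\overline{\mathcal M}^{\,7}_{1,1}$ has degree at least $1/14$. So $\theta$ has no zeros, and $\deg L_0=1/168$. ∎

### 3.4 The first two Hodge bundles

Assume from now on that $k\ge2$ and $(p,g,n)\ne(5,2,0)$. Let $V=V_g(2,\dots,2)$.

For an edge $e$ of a trivalent graph, define a colouring $c_e$ as follows.

* For $p=7$, colour $e$ by 4.
* For $p=5$, colour $e$ by 0. If $e$ is a loop, also colour by 0 its *stem*, the other edge at its vertex.

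All remaining edges receive the colour 2.

**Lemma 3.** *The indices of $V$ are integers between $0$ and $(p-3)k/4$. At a point with trivalent dual graph, $E^0$ is spanned by the constant colouring 2, and $E^1$ has the basis $(c_e)$. Thus $\operatorname{rk}E^0=1$ and $\operatorname{rk}E^1=m$. In the range $(*)$ we have $w\le3$ and $E^2\ne0$.*

*Proof.* The graph has $k$ vertices and $m$ edges. The bounds on the index follow from (3) and Lemma 2.

The vertices with $\delta=\frac12$ are exactly the vertices of odd degree in the subgraph of colour 0 (for $p=5$) or colour 4 (for $p=7$). Their number is even, so the index is an integer. Index zero forces the constant colouring.

For $p=5$, index one means that the subgraph of colour 0 has exactly two vertices. If their degrees are $(1,1)$, it is a single edge. If they are $(1,3)$, it is a loop with its stem. Degrees $(3,3)$ occur only for $(g,n)=(2,0)$.

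For $p=7$, index one arises in two ways. There may be two vertices of type $224$, joined by their edge of colour 4. Or there may be a single vertex not of type $222$, which must then carry a loop of colour 4.

Finally, there is a loopless trivalent graph containing a path through all its vertices: take a path if $g=0$, and a cycle with $g-1$ chords if $g\ge1$, and attach legs. For $p=5$ and $k\ge4$, colouring two disjoint edges by 0 gives index 2. For $p=7$, colouring one edge by 0 gives index 2. ∎

## 4. The infinitesimal Torelli property

The determinant of $\theta:TX\to\mathrm{Hom}(E^0,E^1)$ is a holomorphic section of the line bundle
$$\mathcal L=K_X\otimes\det\mathrm{Hom}(E^0,E^1).$$
Let $\Delta\subset X$ be the reduced divisor of curves with an unmarked elliptic tail. It is empty if $g=0$.

**Proposition 4.** *The divisor of $\det\theta$ is $0$ if $p=7$, and is $\Delta$ if $p=5$.*

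*Proof.* **The section is not identically zero.** Take a point whose dual graph is trivalent and loopless. Each coordinate axis $t_e$ is a branch of a stratum parametrized by $\overline{\mathcal M}^{\,p}_{0,4}$. Along this stratum, $E^0$ lies in the block $V_0(2,2,2,2)$. By Lemma 2, $\theta(\partial/\partial t_e)$ maps $E^0$ onto the line of $c_e$. By Lemma 3, $\theta$ is an isomorphism at this point.

**For $p=5$ it vanishes on $\Delta$.** By (3), each of $V_1(0)$ and $V_1(2)$ has a single index. So the Hodge filtration is constant when only the modulus of an elliptic tail varies, and $\theta$ kills that direction.

Put $Z=\operatorname{div}(\det\theta)$ for $p=7$, and $Z=\operatorname{div}(\det\theta)-\Delta$ for $p=5$. This divisor is effective.

The one-dimensional strata span the space of numerical curve classes of the projective variety $\overline M_{g,n}$ (see [GKM, GV]). A numerically trivial effective divisor on a projective variety is zero. So it suffices to show that $Z$ has degree zero on each one-dimensional stratum.

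**The degree on a stratum.** The dual graph of such a stratum has $m-1$ edges and one special vertex $v$, of type $(0,4)$ or $(1,1)$. Its other vertices have type $(0,3)$. The stratum is parametrized by $B=\overline{\mathcal M}^{\,p}_{0,4}$ or $B=\overline{\mathcal M}^{\,p}_{1,1}$.

Let $\psi$ be the degree of a cotangent line class on $B$. It is $1$ in the first case and $1/24$ in the second. Let $n_e\in\{0,1,2\}$ be the number of ends of the edge $e$ at $v$. The $p$-th power of the normal line at the node $e$ is the tensor product of the two tangent lines at that node. Hence
$$\deg TX|_B=\deg TB-\sum_e n_e\psi/p . \tag{5}$$

First let $p=5$ and let $v$ have type $(1,1)$. All Hodge bundles are flat on $B$, so (5) gives
$$\deg\mathcal L|_B=-\tfrac1{60}+\tfrac1{120}=-\tfrac1{120}.$$
This equals $\Delta\cdot B=-\psi/5$, as required.

In the other cases, define $c_e$ for the edges of this graph by the rule of §3.4, using the stem rule only for loops at trivalent vertices. Apply Lemma 3 at a boundary point of $B$. For type $(0,4)$, choose a boundary point at which no loop at $v$ remains a loop. We find:

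* $E^0|_B$ is the first piece of the block of constant colour 2. Call its degree $d_0$.
* $E^1|_B$ is the direct sum of the second piece of that block and the first pieces of the blocks $c_e$. Call the degrees of the latter $d_e$.

By Lemma 2, the second piece of the constant block has degree $d_0+\deg TB$. With (5), this gives
$$\deg\mathcal L|_B=\sum_e\bigl(d_e-d_0+n_e\psi/p\bigr). \tag{6}$$

For $p=7$, the table in Lemma 2 says precisely that $d_e=d_0-n_e\psi/p$. So (6) vanishes.

For $p=5$ and $v$ of type $(0,4)$, we have $d_0=1/5$, and the terms of (6) are as follows.

| edge $e$ | $d_e$ | $n_e$ | term |
|---|---|---|---|
| a loop at $v$ | $0$ | $2$ | $1/5$ |
| exactly one end at $v$ | $0$ | $1$ | $0$ |
| a loop whose stem ends at $v$ | $0$ | $0$ | $-1/5$ |
| any other edge | $1/5$ | $0$ | $0$ |

These are also the contributions to $\Delta\cdot B$. There is at most one loop at $v$, since $(g,n)\ne(2,0)$. Such a loop splits off as an elliptic tail at exactly one cone point of $B$, which contributes $1/5$. An elliptic tail attached at $v$ contributes the degree $-1/5$ of its normal line. Other elliptic tails contribute zero. Thus $Z\cdot B=0$ in every case. ∎

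### The orbifold $Y$

For $p=7$, let $Y$ be the effective orbifold underlying $X$. It differs from $X$ only for $(g,n)=(2,0)$, where we divide by the hyperelliptic involution $\iota$. Since $\iota$ is central and the image is Zariski dense [LW], we have $\rho_7(\iota)=1$. So the variation descends to $Y$.

For $p=5$, we use the elliptic tail contraction of Deroin–Marché [DM, §§1.4 and 2]. For $(g,n)\ne(2,0)$, they construct a holomorphic map $X\to Y$ onto a compact complex orbifold which induces an isomorphism of fundamental groups. It forgets the moduli of the elliptic tails. It is an isomorphism away from $\Delta$, and it sends $\Delta$ to a set of codimension two. (Transversally it is the blow-down of a $(-1)$-curve: $\overline{\mathcal M}^{\,5}_{1,1}$ is covered by $\mathbb P^1$ with degree 120, and its normal degree is $-1/120$.) In genus zero, $Y=X$.

We saw that the Hodge filtration is constant along the fibres of this contraction. It therefore descends to a holomorphic filtration on $\widetilde Y$. The positivity conditions hold at every point, and transversality holds by density. So we obtain a variation on $Y$.

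By Proposition 4, its determinant $\det\theta$ is nonzero outside a set of codimension two. The zero set of a section of a line bundle on a smooth chart is empty or has codimension one. Hence $\det\theta$ vanishes nowhere on $Y$. We have proved the following.

**Corollary 5.** *Let $p\in\{5,7\}$, $k\ge2$ and $(p,g,n)\ne(5,2,0)$. The representation $\rho_p$ underlies a variation on a compact effective orbifold $Y$ of dimension $m$, with $\operatorname{rk}E^0=1$ and with $\theta:TY\to\mathrm{Hom}(E^0,E^1)$ an isomorphism. The group $\pi_1(Y)$ is $\mathrm{Mod}_{g,n}/N_p$, further divided by $\iota$ if $(g,n)=(2,0)$.*

## 5. Proofs of Theorems A and B

Assume $(*)$. By Lemma 3 and Corollary 5, Theorem D applies to $Y$. So $\rho_p$ is faithful on $\pi_1(Y)$. This is Theorem A.

Moreover $\Gamma\cong\pi_1(Y)$ acts properly and cocompactly on the contractible manifold $\widetilde Y$, which $\ell$ embeds in $\mathbb P_+$. By Selberg's lemma, $\Gamma$ is virtually torsion-free. Hence its virtual cohomological dimension is $2m$.

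**Infinite index.** The polarization $h$ has signature
$$(r,s)=(1+\operatorname{rk}E^2,\ m+\operatorname{rk}E^3).$$
Since $E^2\ne0$, we have $rs>m$.

The TQFT Hermitian form is definite at one archimedean place, so it is anisotropic. Hence $\Lambda$ is a cocompact lattice in the product of the projective unitary groups at the archimedean places.

Suppose $\Gamma$ had finite index in $\Lambda$. Since $\Gamma$ is infinite, Borel's density theorem would show that $V$ is irreducible. Then $h$ would be proportional to the TQFT form at our chosen place, so one factor of the product would be $\mathrm{PU}(r,s)$. Its symmetric space has dimension $2rs$. We would obtain
$$2m=\operatorname{vcd}\Gamma=\operatorname{vcd}\Lambda\ge2rs>2m,$$
a contradiction.

For example, for $p=5$ and the closed surface of genus 3, the Hodge numbers are $(1,6,8)$. The group $\Gamma$ has virtual cohomological dimension 12, while $\Lambda\subset\mathrm{PU}(9,6)$ has virtual cohomological dimension 108.

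**The stabilizer.** Let $n=0$, so that $\Gamma$ is Zariski dense [LW]. Let $H\subset\mathrm{PU}(V,h)$ be the stabilizer of the closed submanifold $\ell(\widetilde Y)\subset\mathbb P_+$.

The group $H$ is closed, and its Lie algebra is normalized by $\Gamma$. So this Lie algebra is zero or all of $\mathfrak{su}(V,h)$. The second case is impossible, because $m<\dim\mathbb P_+$. Thus $H$ is discrete.

The group $H$ acts by isometries on $\widetilde Y$, since the metric is induced by $h$. By irreducibility, choose points $x_i$ such that unit vectors in the lines $\ell(x_i)$ form a basis of $V$. Let $K\subset\widetilde Y$ be compact with $\Gamma K=\widetilde Y$.

The elements of $H$ that send $x_1$ into $K$ send every $x_i$ into a fixed compact set. Their unitary lifts are therefore bounded on a basis, so there are only finitely many such elements. They represent all cosets of $\Gamma$ in $H$. This completes the proof of Theorem B. ∎

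## 6. Fibonacci gates

Let $p=5$, $g=0$ and $6\le n\le9$. The full mapping class group, including classes that permute the marked points, acts on $\widetilde X$ and on $\mathbb P(V)$. By the permutation compatibility in Godfard's theorem, $\ell$ is equivariant for this action.

For a multicurve $\sigma$, let $V_\sigma\subset V$ be the subspace on which every component of $\sigma$ has colour 2.

**Proposition 6.** *A mapping class $f$ preserves $V_\sigma$ if and only if $f\in N_5\cdot\mathrm{Stab}(\sigma)$.*

*Proof.* The "if" direction is clear. For the converse, let $F\subset\pi_1(X)$ be the finite abelian group generated by the twists about the components of $\sigma$. By Theorem D, its fixed set $W=\widetilde X^F$ is a connected complex submanifold.

The map $\ell$ sends $W$ into the disjoint union of the projectivized joint eigenspaces of these twists, and hence into one of them. The set $W$ contains a point at which a pants decomposition containing $\sigma$ is pinched. At that point, $\ell$ is the line of the constant colouring 2. So $\ell(W)\subset\mathbb P(V_\sigma)$.

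Conversely, if $\ell(x)\in\mathbb P(V_\sigma)$, then $F$ fixes $\ell(x)$. Since $\ell$ is injective, $F$ fixes $x$. Therefore
$$W=\ell^{-1}\bigl(\mathbb P(V_\sigma)\bigr),$$
and $f$ preserves $W$.

Near a point where exactly $\sigma$ is pinched, $W$ is given by the equations $t_e=0$ for $e\in\sigma$. By analytic continuation, every point of $W$ has at least $|\sigma|$ nodes. The set $W^\circ\subset W$ of points with exactly $|\sigma|$ nodes is the complement of a proper analytic subset, so it is connected.

The $N_5$-orbit of the pinched multicurve is locally constant on $W^\circ$. It therefore equals $N_5\sigma$ throughout $W^\circ$. Since $f$ preserves $W^\circ$, we obtain $f(\sigma)\in N_5\sigma$. ∎

*Proof of Theorem C.* The Fibonacci anyon $\tau$ is the colour 2. Up to phases, braids act through a unitary Galois conjugate of $\rho_5$. The subspaces $V_\sigma$ are defined over the cyclotomic field, so Proposition 6 holds for that conjugate as well. Each qubit is a copy of $V_0(2,2,2,2)$. The three encodings are as follows.

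* *Six anyons of trivial total charge.* Here $n=6$. The computational subspace is $V_\sigma$, where $\sigma$ separates the two triples.
* *Six anyons of total charge $\tau$.* Here $n=7$. The computational subspace is $V_\sigma$, where $\sigma$ consists of the two curves surrounding the triples.
* *Eight anyons, in two groups of four of trivial charge.* Here $n=8$. The computational subspace is the orthogonal complement of $V_\sigma$, where $\sigma$ separates the two groups.

In each case a leakage-free braid preserves $V_\sigma$. By Proposition 6 it acts, up to a phase, as a mapping class preserving $\sigma$. Such a class either preserves or exchanges the two discs that carry the qubits. By the gluing axiom, it acts on the computational subspace as $U_1\otimes U_2$ or $\mathrm{SWAP}\circ(U_1\otimes U_2)$. ∎
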